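# No Linear-Time Approximation for Fourier Transforms and Oscillatory Kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fast multipole method applies an $N\times N$ non-oscillatory kernel matrix to fixed accuracy in $O(N)$ operations. For oscillatory kernels, including the Fourier and high-frequency Helmholtz kernels, the classical algorithms take $O(N\log N)$. We prove that linear time is impossible. For every smooth nondegenerate phase, any linear circuit that approximates the kernel matrix to a small fixed relative error has $\Omega(N\sqrt{\log N})$ gates. The depth and the constants of the circuit are unrestricted. For the Fourier transform we determine the trade-off between accuracy and size: correlation $\gamma$ costs $\gamma^2N\sqrt{\log N}$ gates, up to an additive $N$ and a factor $(\log N)^{o(1)}$. The proofs use two theorems of OpenAI on planar tensor prices, which we quote. We give applications to wave scattering, fast Johnson–Lindenstrauss transforms, nonuniform Fourier transforms and neural networks.

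## 1 Introduction

Fast algorithms for dense matrices usually return approximations, and this can save a great deal. A generic small perturbation of the identity needs order $N^2$ operations to apply exactly and none to apply approximately. Lower bounds for exact computation therefore leave open whether the transforms of numerical analysis can be applied in linear time. We answer this question for oscillatory transforms.

### 1.1 Review of fast transforms

A *linear circuit* is a sequence of gates. Each gate forms $au+bv$, where $u,v$ are inputs or earlier gates and $a,b\in\mathbb C$ are arbitrary constants. Each output is a scalar multiple of an input or a gate. Let $\mathsf C(X)$ be the least number of gates in a circuit for $z\mapsto Xz$. Precomputation is free in this model. The FFT, multipole methods and butterfly algorithms are all linear circuits.

Put $N=q^d$ and $e(t)=e^{2\pi it}$. We consider the matrices

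$$
K_{jk}=N^{-1/2}A(j/q,k/q)\,e\big(q\,\varphi(j/q,k/q)\big),\qquad j,k\in\{0,\dots,q-1\}^d. \tag{1}
$$

They discretize oscillatory integral operators with a fixed number of points per wavelength. The choice $A=1$, $\varphi(x,y)=x\cdot y$ gives the Fourier transform. At fixed accuracy, high-frequency multipole and butterfly algorithms reach $O(N\log N)$ operations for the standard examples [Rok93, MB96, CDY09]. For the Laplace kernel, which does not oscillate, $O(N)$ suffice [GR87].

### 1.2 Our contribution: lower bounds that survive approximation

We show that a nondegenerate phase forces $\Omega(N\sqrt{\log N})$ gates on every matrix close to $K$. To our knowledge, no superlinear bound was known in this model for approximating the Fourier transform, or for applying a general kernel (1) even exactly.

A general phase has no group structure. We show that four applications of the kernel nevertheless perform many different shifts at once. The construction takes the Kronecker product with a large auxiliary register, which carries information between the input and output sides and is approximately restored at the end. We then prove that these shifts are expensive even approximately, whatever the size of the register.

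### 1.3 Related work

The $\Omega(N\log N)$ bounds of Morgenstern [Mor73] and Chazelle [Cha98] assume bounded constants. So does the barrier for dimensionality reduction in [FHL23]. Ailon [Ail13] assumes unitary gates. Engquist and Zhao [EZ18] show that the Helmholtz kernel has high numerical rank, which rules out one family of algorithms.

The closest result is OpenAI's theorem [OAIc, Theorem 1.1]. It states that the *exact* Fourier transform of an abelian group of order $N$ needs $\Omega(N\sqrt{\log N})$ gates and has circuits of size $N(\log N)^{1/2+o(1)}$. Tomar [Tom26] extends this to Kronecker powers, and Cao, Qi and Wang [CQW26] sharpen the associated rigidity bounds. These results allow sparse or low-rank errors, but not errors that are only small in norm. Feng [Fen26, Section 14] treats errors in norm for a sum of two low-rank tensors with crossed index pairings.

From [OAIc], as described in [Tom26, CQW26], we take two ideas: comparing sparse and low-rank tensors on a thin rectangle, and splitting a circuit by running it for several time steps. Reductions to shifting go back to Valiant [Val77]; see also [AFKL19]. Our use of an uninitialized register follows Ben-Or and Cleve [BC92] and catalytic computation [BCKLS14]. The random translations in Section 3.2 are those of Alman and Williams [AW17].

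Our lower bounds depend on Theorem 4.1, which comes from the unrefereed preprints [OAIa, OAIb]. We use it as stated in [Fen26] and do not reprove it.

### 1.4 Organization of the paper

Section 2 states the two main theorems and their applications. Section 3 derives both from a lower bound for approximate routing, Proposition 3.1. Section 4 proves that proposition, and Section 5 discusses what remains open. The estimates for oscillatory sums are in Appendix A. Appendix B proves a copying rule for prices.

### 1.5 Notation

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and $\langle X,Y\rangle=\sum X_{jk}\overline{Y_{jk}}$. The *correlation* of nonzero $X,Y$ is $|\langle X,Y\rangle|/(\|X\|_F\|Y\|_F)$. If $\|X-Y\|_F\le\delta\|Y\|_F$ with $\delta<1$, it is at least $\sqrt{1-\delta^2}$. Logarithms have base two, and $[T]=\{0,\dots,T-1\}$.

## 2 Main results for approximate transforms

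**Theorem 2.1.** *Fix $d\ge1$, a real phase $\varphi$ and a bounded amplitude $A$ on $[0,1]^d\times[0,1]^d$. Suppose that near some interior point $(x_0,y_0)$ the phase is smooth and the amplitude is continuous, with*

$$
A(x_0,y_0)\ne0,\qquad \det\partial_x\partial_y\varphi(x_0,y_0)\ne0 .
$$

*Then there are $\eta,c>0$ such that, for all large $q$, every matrix $X$ with $\|X-K\|_F\le\eta\sqrt N$ satisfies*

$$
\mathsf C(X)\ge cN\sqrt{\log N}.
$$

**Remark 2.1.** Since $\|K\|_F=\Theta(\sqrt N)$, the hypothesis is a fixed relative error. It also follows from $\|X-K\|\le\eta$. The exponent $1/2$ cannot be raised, because the class contains the Fourier transform.

For the Fourier transform, much weaker accuracy is already expensive.

**Theorem 2.2.** *There is an absolute $c_0>0$ with the following property. Let $F$ be the unitary Fourier matrix of an abelian group of order $N$. If $X$ has correlation at least $\gamma$ with $F$, then*

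$$
\mathsf C(X)+N\ge c_0\gamma^2N\sqrt{\log N}.
$$

**Remark 2.2.** The dependence on $\gamma$ is optimal. Suppose $N$ is a power of two and $\gamma^2\ge1/N$. Choose a subgroup of index $J$ with $\gamma^2\le1/J<2\gamma^2$, and set the columns of $F$ outside it to zero. The result has correlation $J^{-1/2}$ with $F$. Its rows are multiples of rows of the Fourier matrix of the subgroup, so $\gamma^2N(\log N)^{1/2+o(1)}$ gates suffice by [OAIc].

### 2.1 Preliminaries

Rescaling, permuting or deleting rows and columns does not increase $\mathsf C$. For $N\times N$ matrices,

$$
\mathsf C(X+X')\le\mathsf C(X)+\mathsf C(X')+N,\qquad \mathsf C(X^*)\le\mathsf C(X)+N .
$$

The second inequality is the transposition principle: reverse the wires and conjugate the constants.

### 2.2 Applications

**Corollary 2.1 (wave scattering).** *Let $\sigma_1,\sigma_2:[0,1]^2\to\mathbb R^3$ be disjoint smooth surface patches. Suppose some chord joining interior points of the two is tangent to neither. Fix $\kappa_0>0$ and put $r_{jk}=|\sigma_1(j/q)-\sigma_2(k/q)|$. Approximating the Helmholtz matrix $\big(e(\kappa_0q\,r_{jk})/r_{jk}\big)$, of order $N=q^2$, to a small enough fixed relative Frobenius error needs $\Omega(N\sqrt{\log N})$ gates.*

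*Proof.* Let $r$ be the length of the chord and $\Pi$ the orthogonal projection onto the plane normal to it. The mixed Hessian of $\kappa_0|\sigma_1(x)-\sigma_2(y)|$ is $-\kappa_0r^{-1}(\Pi D\sigma_1)^{\top}(\Pi D\sigma_2)$. Each factor $\Pi D\sigma_i$ maps $\mathbb R^2$ onto that plane, so Theorem 2.1 applies. ∎

**Corollary 2.2 (subsampled and nonuniform transforms).**

1. *Let $\Phi$ consist of $s$ distinct rows of $F$ with arbitrary column signs, as in subsampled versions of the fast Johnson–Lindenstrauss transform [AC09]. If $\|X-\Phi\|_F\le\frac12\|\Phi\|_F$, then $\mathsf C(X)+N\ge\frac34c_0s\sqrt{\log N}$.*
2. *Let $V_{jk}=e(kx_j)$, $k\in[N]$. If the nodes $x_j\in\mathbb R/\mathbb Z$ meet $s$ of the arcs $[\frac{l-1/2}N,\frac{l+1/2}N)$, then $\mathsf C(V)+N\ge\frac4{\pi^2}c_0s\sqrt{\log N}$.*

*Proof.* For 1, undo the signs and pad $X$ with zero rows. Its squared correlation with $F$ is at least $3s/(4N)$.

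For 2, keep one node in each occupied arc. We have $|\sum_ke(kt)|\ge2N/\pi$ for $|t|\le1/(2N)$. After adjusting row phases and padding with zeros, the squared correlation is at least $4s/(\pi^2N)$. ∎

**Corollary 2.3 (neural networks).** *Let $f:\mathbb R^N\to\mathbb R^N$ be computed by a feed-forward network with $w$ nonzero weights and arbitrary Lipschitz activations. Let $F$ be the orthogonal Walsh–Hadamard matrix and $z$ a standard Gaussian vector. If $f$ is $\lambda$-Lipschitz and $\mathbb E\|f(z)-Fz\|_2^2\le(1-\delta)N$ with $\delta>0$, then*

$$
w+N\ge c_0(\delta/2\lambda)^2N\sqrt{\log N}.
$$

*Proof.* Gaussian integration by parts gives $\mathbb E\langle Df(z),F\rangle=\mathbb E\langle f(z),Fz\rangle\ge\delta N/2$. Choose $z$ with $\langle Df(z),F\rangle\ge\delta N/2$ at which all neurons and pre-activations are differentiable. Since $\|Df(z)\|_F\le\lambda\sqrt N$, the correlation is at least $\delta/(2\lambda)$.

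For Lipschitz $\sigma$, the gradient of $\sigma\circ u$ vanishes on the kernel of $\nabla u$, so it is a multiple of $\nabla u$. Hence $\mathsf C(Df(z))\le w$. ∎

## 3 Bounding the circuit size in Theorems 2.1 and 2.2

### 3.1 Approximate routing

A *block circuit of width $W$* is a linear circuit whose nodes hold vectors of dimension at most $W$ and whose constants are matrices. We call its input and output labels *positions*. A matrix is *local* if it is block diagonal with respect to positions. Local factors cost no gates, passing to a submatrix costs none, and a circuit for $X$ is also a block circuit for $X\otimes I_W$.

Take $N=BT$ positions $(\beta,x)\in[B]\times[T]$. Each holds a vector indexed by $(u,r)\in[T]\times[k]$. The *routing matrix* is the permutation matrix

$$
Y_{B,T,k}:\ e_{\beta,x,u,r}\longmapsto e_{\beta,u,x,r},\qquad\text{of order } D=NTk .
$$

It sends a packet of dimension $k$ from every position to every position with the same $\beta$.

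**Proposition 3.1.** *For every $\alpha\in(0,1]$ there are $\varepsilon_\alpha,c_\alpha>0$ such that the following holds for all large $N=BT$ with $T\ge N^\alpha$, uniformly in $k\ge1$. Suppose $M$ has a block circuit of width $2Tk$ with $g$ gates, and*

$$
\|M+L_0-Y_{B,T,k}\|_F\le\tfrac12\sqrt D,\qquad \operatorname{rank}L_0\le\varepsilon_\alpha D .
$$

*Then $g\ge c_\alpha N\sqrt{\log N}$.*

The proof is in Section 4. The term $L_0$ lets us compose approximations whose spectral norms are not controlled.

**Lemma 3.1.** *Let $U$ be unitary of order $N$. Let $\Psi(U)$ be a product of local unitary matrices and at most four factors $U\otimes I_W$ or $U^*\otimes I_W$. Suppose $\|X-U\|_F\le\eta\sqrt N$, and let $\Psi(X)$ be the same product with $X$ in place of $U$. Then $\Psi(X)$ has a block circuit of width $W$ with at most $4(\mathsf C(X)+N)$ gates, and some $L_0$ satisfies*

$$
\|\Psi(X)+L_0-\Psi(U)\|_F\le15\eta\sqrt{NW},\qquad\operatorname{rank}L_0\le4\eta^2NW .
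$$

*Proof.* The gate count follows from Section 2.1. At most $\eta^2N$ singular values of $X-U$ exceed one. Removing them gives $X_1$ with $\operatorname{rank}(X-X_1)\le\eta^2N$, $\|X_1\|\le2$ and $\|X_1-U\|_F\le\eta\sqrt N$. Put $L_0=\Psi(X_1)-\Psi(X)$. Both estimates follow by replacing the factors one at a time, with $15=1+2+4+8$. ∎

### 3.2 Proof of Theorem 2.2

Write $F_{\omega x}=N^{-1/2}\chi(\omega,x)$, where $\chi$ is a symmetric nondegenerate bicharacter of the group. Fix $\eta>0$ with $15\eta\le\frac12$ and $4\eta^2\le\varepsilon_1$.

We first improve the accuracy. Scale $X$ so that $\langle X,F\rangle=N$. Then $\|X\|_F^2\le N/\gamma^2$. For group elements $b,c$ define

$$
X^{b,c}_{\omega x}=X_{\omega+b,\,x+c}\,\frac{F_{\omega x}}{F_{\omega+b,\,x+c}} .
$$

The ratio is a unimodular function of $\omega$ times a unimodular function of $x$. So $X^{b,c}$ has the same norm and circuit size as $X$. Its mean over uniform $b,c$ is $N^{-1}\langle X,F\rangle F=F$.

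An average of $s=\lceil(\eta\gamma)^{-2}\rceil$ independent samples has expected squared distance at most $\eta^2N$ from $F$. Thus some $\bar X$ satisfies

$$
\|\bar X-F\|_F\le\eta\sqrt N,\qquad\mathsf C(\bar X)\le s(\mathsf C(X)+N).
$$

Next we build routing from $F$. Let $\Lambda$ be the local diagonal matrix that multiplies $e_{\omega,a}$ by $\chi(\omega,-a)$. Then $(F\otimes I)\Lambda(F\otimes I)$ sends $e_{x,a}$ to $e_{a-x,a}$. Precede it by the local permutation $(x,u)\mapsto(x,x+u)$ and follow it by $(y,a)\mapsto(y,a-y)$. The resulting product $\Psi(F)$ equals $Y_{1,N,1}$.

Lemma 3.1 and Proposition 3.1 give $4(\mathsf C(\bar X)+N)\ge c_1N\sqrt{\log N}$ for large $N$. Since $s=O(\gamma^{-2})$, the theorem follows. Decreasing $c_0$ covers the remaining values of $N$. ∎

### 3.3 Proof of Theorem 2.1

Consider the grid $[p]^d$, with $N'=p^d$ and $Q=\lfloor p^{1/5}\rfloor$. Divide $[0,1)^d$ into $Q^d$ congruent half-open cubes, called *cells*. Let $\Pi_I$ project onto the indices $k$ with $k/p$ in the cell $I$. Let $P$ be the cyclic shift of the first coordinate, and put

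$$
\operatorname{off}(Z)=Z-\sum_I\Pi_IZ\Pi_I .
$$

The next proposition is proved in Appendix A.

**Proposition 3.2.** *Under the hypotheses of Theorem 2.1, for every $\varepsilon>0$ there are $\eta,c'>0$ such that the following holds for large $q$. If $\|X-K\|_F\le\eta\sqrt N$, then there are an integer $p\ge c'q$, a submatrix $X'$ of $X$ indexed by $[p]^d$ with rescaled rows and columns, and a unitary $U$, such that $\|X'-U\|_F\le\varepsilon\sqrt{N'}$ and:*

*(a) There are diagonal matrices $\Lambda_I$, each constant on cells and with $\Lambda_I^Q$ equal to the identity, such that for all integers $|a|\le\sqrt Q$,*

$$
\Big\|UP^a-\sum_I\Lambda_I^aU\Pi_I\Big\|_F\le\varepsilon\sqrt{N'} .
$$

*(b) Every diagonal unitary $\Lambda$ that is constant on cells satisfies $\|\operatorname{off}(U^*\Lambda U)\|_F\le\varepsilon\sqrt{N'}$.*

By (a), shifting an input supported in the cell $I$ amounts to multiplying the output by $\Lambda_I^a$. The difficulty is that this multiplier depends on $I$, which is not available on the output side. We pass it through a register.

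Let $\Gamma=(\mathbb Z/Q)^{\text{cells}}$, and let $\tau_I$ translate $\mathbb C^\Gamma$ by the basis element $1_I$. For $r\in\Gamma$ put

$$
\Lambda_r=\prod_I\Lambda_I^{r_I},\qquad G_r=U^*\Lambda_rU .
$$

Define the unitary matrices

$$
\mathbf G=\sum_rG_r\otimes e_re_r^{\top},\qquad\mathbf A=\sum_I\Pi_I\otimes\tau_I .
$$

Let $T=\lfloor\sqrt Q\rfloor$. We claim that for $|a|<T$ and large $q$,

$$
\big\|\mathbf G^*\mathbf A^{-a}\mathbf G\mathbf A^a-P^a\otimes I\big\|_F\le4\varepsilon\sqrt{N'|\Gamma|}. \tag{2}
$$

This is trivial for $a=0$, so let $a\neq0$. By unitarity, the left side equals $\|\mathbf G\mathbf A^a-\mathbf A^a\mathbf G(P^a\otimes I)\|_F$. The block column of this difference indexed by $r$ is

$$
\sum_I\big(G_{r+a1_I}\Pi_I-\Pi_IG_rP^a\big)\otimes e_{r+a1_I},
$$

and the vectors $e_{r+a1_I}$ are distinct. Split each coefficient as

$$
U^*\Lambda_r(\Lambda_I^aU-UP^a)\Pi_I+\big(G_rP^a\Pi_I-\Pi_IG_rP^a\big).
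$$

By (a), the squared norms of the first terms sum to at most $\varepsilon^2N'$. Those of the second terms sum to $2\|\operatorname{off}(G_rP^a)\|_F^2$.

The shift $P^a$ moves only an $O(TQ/p)=o(1)$ fraction of the indices to another cell. So (b) gives $\|\operatorname{off}(G_rP^a)\|_F\le2\varepsilon\sqrt{N'}$. Since $1+2\sqrt2<4$, this proves (2).

Let $\Psi(U)$ be the direct sum of $\mathbf G^*\mathbf A^{-a}\mathbf G\mathbf A^a$ over $|a|<T$. It has the form required by Lemma 3.1, with $W=(2T-1)|\Gamma|$. Hence some $L_0$ of rank at most $4\varepsilon^2N'W$ satisfies

$$
\Big\|\Psi(X')+L_0-\bigoplus_aP^a\otimes I\Big\|_F\le19\varepsilon\sqrt{N'W}.
$$

Cut each grid line in the first coordinate direction into runs of $T$ consecutive positions, and discard the remainder. This leaves $BT\ge N'/2$ positions. At the input position $(\beta,x)$, keep only the summands $a=u-x$ with $u\in[T]$. At the output position $(\beta,y)$, keep only the summands $a=y-v$ with $v\in[T]$.

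The resulting submatrix of $\bigoplus_aP^a\otimes I$ is $Y_{B,T,|\Gamma|}$, and its order satisfies $D\ge N'W/4$. On this submatrix the error is at most $38\varepsilon\sqrt D$, and the correction has rank at most $16\varepsilon^2D$.

For large $q$ we have $T\ge(BT)^\alpha$ with $\alpha=1/(11d)$. Choose $\varepsilon$ so that $38\varepsilon\le\frac12$ and $16\varepsilon^2\le\varepsilon_\alpha$. Proposition 3.1 gives

$$
4(\mathsf C(X)+N')\ge c_\alpha BT\sqrt{\log BT}.
$$

Since $BT\ge(c')^dN/2$, the theorem follows. ∎

## 4 Bounding the cost of routing in Proposition 3.1

### 4.1 Proof ingredients

A *placed tensor* is a real tensor with one finite-dimensional space at each of finitely many points of the plane, called *sites*. A *restriction* applies a linear map at each site. In a tensor product, factors at the same site are grouped.

For a set $\mathcal S$ of sites, let $\Delta(\mathcal S)$ be half the perimeter of its convex hull. For two sites this is their distance. The *shared label* $\mathcal D_{\mathcal S}(t)$ is $\sum_{i\in[t]}\bigotimes_{\mathcal S}e_i$. A shared label on two sites is a *wire* of dimension $t$.

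**Theorem 4.1** (OpenAI [OAIa, Theorems 1.1 and 5.3; OAIb, Theorems 5.8 and 8.3], as stated in [Fen26, Section 1]). *There is a nonempty class of functions $H$ on placed tensors, the compatible Euclidean spectral prices, with the following properties.*

1. *On a set $\mathcal S$ of at least two sites, $H=\Delta(\mathcal S)\log\phi_{\mathcal S}$. The function $\phi_{\mathcal S}\ge0$ adds on direct sums, multiplies on tensor products, and does not increase under restriction. It is zero at zero and one on nonzero simple tensors. Adding a site with a one-dimensional space does not change $H$.*
2. *Every $H$ gives a product of shared labels $Y=\bigotimes_\nu\mathcal D_{\mathcal S_\nu}(t_\nu)$ the price $w(Y)=\sum_\nu\Delta(\mathcal S_\nu)\log t_\nu$.*
3. *Let $Y$ be such a product on $\mathcal S$, with $\Delta(\mathcal S)>0$. If a real tensor $X$ of the same format has correlation $\gamma>0$ with $Y$, then*

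$$
w(Y)\le\sup_HH(X)+\Delta(\mathcal S)\log\gamma^{-2}.
$$

The loss in part 3 does not depend on the dimensions. This is why the register in Section 3.3 may be so large.

A sum is a restriction of a direct sum, so part 1 gives

$$
H(X_1+\dots+X_s)\le\max_iH(X_i)+\Delta(\mathcal S)\log s. \tag{3}
$$

We also need the copying rule of [OAIa]. Part 3 takes a supremum over the whole class, so Appendix B derives the rule for every $H$ from parts 1 and 2.

**Lemma 4.1.** *Suppose the spaces at sites $O,O'$ are direct sums indexed by $a\in[t]$. Let $\mathcal T=\sum_a\mathcal T_a$, where $\mathcal T_a$ lies in the $a$th summand at both sites. Put $\mathcal T'=\sum_a\mathcal T_a\otimes e_a$, with the new factor at a further site $Z$. Then*

$$
H(\mathcal T')\le H(\mathcal T)+\tfrac12\big(|OZ|+|O'Z|-|OO'|\big)\log t .
$$

The next lemma handles circuits of arbitrary depth. A *block* of a matrix is the submatrix between one input position and one output position.

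**Lemma 4.2.** *Let $M$ have a block circuit of width $W$ with $g$ gates and $N$ output positions. For every integer $R\ge1$, the matrix $M\otimes I_R$ is a limit of matrices $S+L$, where $S$ has at most $2^RN$ nonzero blocks and $\operatorname{rank}L\le gW$.*

*Proof.* Collect the gate coefficients in a strictly lower triangular matrix $E$ acting on the direct sum of all node spaces. Its input rows are zero, so $\operatorname{rank}E\le gW$. With $J$ inserting the inputs and $J'$ reading the outputs, $M=J'(I-E)^{-1}J$. For an $R\times R$ matrix $Z$ define

$$
M(Z)=(J'\otimes I)(I-E\otimes Z)^{-1}(J\otimes I)=\sum_{i\ge0}J'E^iJ\otimes Z^i .
$$

This is a polynomial in $Z$, and $M(I)=M\otimes I_R$.

Take $Z$ diagonal, with distinct entries close to one. It is similar to a companion matrix, so $Z=Z_0+Z_1$ with $Z_0^R=0$ and $\operatorname{rank}Z_1\le1$. Put $S=M(Z_0)$ and $L=M(Z)-M(Z_0)$.

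By the resolvent identity, $L$ factors through $E\otimes Z_1$, so its rank is at most $gW$. Only paths of length less than $R$ contribute to $S$. Gates have fan-in two, so each output is reached by such paths from at most $2^R$ inputs. ∎

### 4.2 Placement of the routing tensor

Put $n=\log N$, $m=\log T$, $\kappa=\log k$ and $f(z)=\sqrt{1+z^2}$. Then $\log D=n+m+\kappa$.

View a real matrix with column index $(\beta,x,u,r)$ and row index $(\beta',y,v,r')$ as a tensor on six sites. For $0<\theta\le1$, place the indices as follows.

| Site | Index | Site | Index |
|---|---|---|---|
| $(-1,\theta)$ | $x$ | $(1,\theta)$ | $y$ |
| $(-1,0)$ | $\beta,r$ | $(1,0)$ | $\beta',r'$ |
| $(-1,-\theta)$ | $u$ | $(1,-\theta)$ | $v$ |

These sites have $\Delta=2+2\theta\le4$. The routing matrix $Y=Y_{B,T,k}$ becomes a product of three wires: two crossing diagonals of dimension $T$, and a middle wire of dimension $Bk$. Hence

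$$
w(Y)=4mf(\theta)+2(n-m+\kappa). \tag{4}
$$

### 4.3 Proof of Proposition 3.1

**Lemma 4.3.** *Suppose $T\ge N^\alpha$ and $n\ge225/\alpha^2$, and put $R=\lfloor\alpha\sqrt n/15\rfloor$. Let $S,L$ be real matrices such that $S$ has at most $2^RN$ nonzero blocks and $\|S+L-Y\|_F^2\le D/2$. Then*

$$
\operatorname{rank}L\ge\rho_\alpha D,\qquad\rho_\alpha=2^{-8-900/\alpha^2}.
$$

*Proof.* Take $\theta=15/(\alpha\sqrt n)$ and $h=\alpha\theta/3$. Write $\operatorname{rank}L=2^{-\ell}D$, allowing $\ell=\infty$. We bound both prices for an arbitrary $H$.

*The low-rank part.* Join each left site to $(-\frac12,0)$, and each right site to $(\frac12,0)$, by a wire carrying its indices. Join these two new sites by a wire of dimension $\operatorname{rank}L$. Contracting the two factors of $L$ at the new sites exhibits $L$ as a restriction of these wires. Since $\sqrt{1/4+\theta^2}\le\frac12+\theta^2$,

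$$
H(L)\le4m(\tfrac12+\theta^2)+(n-m+\kappa)+(n+m+\kappa-\ell).
$$

Comparing with (4) and using $f(\theta)\ge1$ gives

$$
w(Y)-H(L)\ge\ell-4m\theta^2\ge\ell-900/\alpha^2. \tag{5}
$$

*The sparse part.* Put $O=(0,0)$ and $O'=(0,h)$. Start with a wire between them whose label ranges over the nonzero blocks of $S$. Its price is at most $h(n+R)$.

The label determines $x,y,\beta,\beta'$ at both ends. Use Lemma 4.1 to copy these four values to their sites. Copying $x$ and $y$ costs at most

$$
m\big(f(\theta)+f(\theta-h)-h\big),
$$

and copying $\beta$ and $\beta'$ costs at most

$$
(n-m)\big(1+f(h)-h\big).
$$

Now add wires that carry $u,v,r,r'$ between their sites and $O$, at price $2mf(\theta)+2\kappa$. At $O$, apply the functional that returns the entry of the labelled block at these four indices. At $O'$, apply the all-ones functional. The result is $S$. The terms linear in $h$ cancel except for $hR$, so

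$$
H(S)\le hR+3mf(\theta)+mf(\theta-h)+(n-m)(1+f(h))+2\kappa .
$$

For $0\le h\le\theta\le1$ we have $f(\theta)-f(\theta-h)\ge\theta h/3$ and $f(h)-1\le h^2/2$. Also $m\ge\alpha n$ and $hR\le\frac13$. Therefore

$$
w(Y)-H(S)\ge\frac{m\theta h}3-\frac{nh^2}2-hR\ge\frac{n\alpha^2\theta^2}{18}-\frac13>12. \tag{6}
$$

*Comparison.* The squared correlation of $S+L$ with $Y$ is at least $\frac12$. Theorem 4.1(3), together with (3), (5) and (6), gives

$$
\min\{12,\ \ell-900/\alpha^2\}\le2\Delta\le8 .
$$

Thus $\ell\le8+900/\alpha^2$. ∎

We now prove the proposition. Take $R$ as in Lemma 4.3 and set $\varepsilon_\alpha=\rho_\alpha/4$. Note that $Y_{B,T,k}\otimes I_R=Y_{B,T,kR}$.

Apply Lemma 4.2 to $M$, add $L_0\otimes I_R$ to the low-rank part, and take real parts. Taking real parts does not increase the error or the number of nonzero blocks, and it at most doubles the rank. With a close enough approximation in Lemma 4.2, we obtain real $S,L$ such that $S$ has at most $2^RN$ nonzero blocks and

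$$
\|S+L-Y_{B,T,kR}\|_F^2\le\frac{DR}2,\qquad
\operatorname{rank}L\le4gTk+2\varepsilon_\alpha DR=DR\Big(\frac{4g}{NR}+\frac{\rho_\alpha}2\Big).
$$

Lemma 4.3, with $kR$ in place of $k$, gives $g\ge\rho_\alpha NR/8$. Since $R\ge\alpha\sqrt n/30$, we may take $c_\alpha=\alpha\rho_\alpha/240$. ∎

## 5 Further discussion

The constants are very small, so the theorems concern asymptotic complexity only. In Theorem 2.1 the permitted error $\eta$ depends on the kernel. We do not know whether every relative error below one is expensive, as it is in Theorem 2.2. The averaging in Section 3.2 uses exact symmetries that a general phase lacks.

Corollary 2.2 covers Johnson–Lindenstrauss transforms obtained by subsampling a Fourier matrix. It does not cover all such transforms. We do not know whether every orthogonal matrix with entries of size $O(N^{-1/2})$ needs a superlinear circuit.

## A Proof of Proposition 3.2

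We choose a small $\zeta$ in terms of $\varepsilon$, then a large integer $\mu$, then a small $\eta$, and finally take $q$ large. Throughout, $|\cdot|$ is the maximum norm on vectors.

**Normal form.** Let $J$ be an integer matrix nearest to $\mu\,(\partial_x\partial_y\varphi(x_0,y_0))^{-1}$. It is invertible for large $\mu$. Put $p=\lfloor q/\mu^2\rfloor$, $j_0=\lfloor qx_0\rfloor$ and $k_0=\lfloor qy_0\rfloor$.

Select the rows $j_0+\mu j$ and the columns $k_0+Jk$, for $j,k\in[p]^d$. The corresponding points lie within $O(1/\mu)$ of $(x_0,y_0)$. The phase on this submatrix is $p\,\psi_0(j/p,k/p)$, where

$$
\psi_0(s,t)=\frac qp\,\varphi\Big(\frac{j_0+\mu ps}q,\ \frac{k_0+pJt}q\Big).
$$

We have $\partial_s\partial_t\psi_0=(\mu p/q)(\partial_x\partial_y\varphi)J=I+O(1/\mu)$, and each further derivative contributes a factor $O(1/\mu)$. Put

$$
\psi(s,t)=\psi_0(s,t)-\psi_0(s,0)-\psi_0(0,t)+\psi_0(0,0)=\int_0^1\!\!\int_0^1s^{\top}(\partial_s\partial_t\psi_0)(us,vt)\,t\,du\,dv .
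$$

Then $\psi(s,t)-s\cdot t$ and its derivatives up to order $d+4$ are bounded by some $\delta=O(1/\mu)$.

Rescale the selected rows and columns to remove the separable phases, and multiply by $\sqrt{N/N'}/A(x_0,y_0)$. Applied to $X$, these operations define $X'$. With

$$
V_{jk}=N'^{-1/2}e\big(p\,\psi(j/p,k/p)\big),
$$

continuity of $A$ gives

$$
\|X'-V\|_F\le\Big(\zeta+\frac{\eta\,N/N'}{|A(x_0,y_0)|}\Big)\sqrt{N'}\le2\zeta\sqrt{N'}
$$

for large $\mu$ and small $\eta$, since $N/N'\le(2\mu^2)^d$.

**A decay estimate.** Let $\Omega$ be the set of indices $k$ with $k/p\in[0,1-\zeta]^d$. Let $\sigma$ be smooth and compactly supported in $(0,1)^d$. Suppose its derivatives of order $i\le d+1$ are $O_\zeta(Q_1^i)$, where $Q_1\ge1$. For distinct $k,k'\in\Omega$ and $w=k'-k$, we claim that

$$
\big|\big(V^*\operatorname{diag}(\sigma(j/p))V\big)_{kk'}\big|=O_\zeta\big((Q_1/|w|)^{d+1}\big). \tag{7}
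$$

By Poisson summation, the entry equals

$$
\sum_{\nu\in\mathbb Z^d}\int\sigma(s)\,e\big((w-p\nu)\cdot s+\xi(s)\big)\,ds ,
$$

where $\xi(s)=p\psi(s,k'/p)-p\psi(s,k/p)-w\cdot s$. The function $\xi$ and its derivatives up to order $d+2$ are $O(\delta|w|)$.

Since $|w|\le(1-\zeta)p$, we have $|w-p\nu|\ge\zeta|w|\max\{1,|\nu|\}$. Take $\delta$ small in terms of $\zeta$. In the coordinate where $w-p\nu$ is largest, the first derivative of the phase has modulus at least $|w-p\nu|/2$, and its higher derivatives have modulus at most $|w-p\nu|$. Integrating by parts $d+1$ times bounds the integral by $O_\zeta((Q_1/|w-p\nu|)^{d+1})$. Summing over $\nu$ proves (7).

**The unitary matrix.** Fix a smooth $b$, compactly supported in $(0,1)^d$, with $0\le b\le1$ and $b=1$ on $[\zeta,1-\zeta]^d$. Let

$$
V_0=\operatorname{diag}\big(\sqrt{b(j/p)}\big)\,V\,\Pi_\Omega ,
$$

where $\Pi_\Omega$ projects onto $\Omega$. Define $F_0$ in the same way from the phase $s\cdot t$. It is a damped Fourier matrix, so $\|F_0\|\le1$.

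The matrix $V_0^*V_0-F_0^*F_0$ has zero diagonal. Its entry at offset $w$ is $O(\delta|w|)$ by comparing phases, and $O_\zeta(|w|^{-d-1})$ by (7). Its absolute row sums therefore tend to zero uniformly as $\delta\to0$. For large $\mu$ we get $\|V_0\|^2\le1+\zeta$.

The matrices $V_0$ and $V$ agree outside an $O(\zeta)$ fraction of the entries. Hence $\|V-V_0\|_F^2=O(\zeta N')$ and $\|V_0\|_F^2\ge(1-O(\zeta))N'$. Each singular value $\lambda$ of $V_0$ satisfies

$$
(\lambda-1)^2\le|1-\lambda^2|\le1-\lambda^2+2\zeta .
$$

Summing, a unitary polar factor $U$ of $V_0$ lies within $O(\sqrt{\zeta N'})$ of each of $V_0$, $V$ and $X'$ in Frobenius norm. The implied constant depends only on $d$.

**Property (a).** For cells $I',I$, choose $\omega_{I'I}\in Q^{-1}\mathbb Z$ within $O(1/Q)$ of $\partial_{t_1}\psi$ on $I'\times I$. Put $\Lambda_I=\sum_{I'}e(\omega_{I'I})\Pi_{I'}$.

Suppose $j/p\in I'$, $k/p\in I$ and $|a|\le\sqrt Q$. Unless the shift wraps around, Taylor's formula gives

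$$
(VP^a)_{jk}=V_{jk}\,e\big(a\,\omega_{I'I}+O(Q^{-1/2})\big).
$$

Only an $o(1)$ fraction of the columns wrap around. So (a) holds for $V$ with error $o(\sqrt{N'})$. Replacing $V$ by $U$ adds at most $2\|U-V\|_F$.

**Property (b).** Write $\Lambda=\sum_I\lambda_I\Pi_I$. Let $b_I$ be $b$ rescaled to the cell $I$, and let $\widetilde\Lambda$ be diagonal with entries $\sum_I\lambda_Ib_I(j/p)$. It agrees with $\Lambda$ outside an $O(\zeta)$ fraction of the rows. The rows of $V_0$ have norm at most one, and $\|V_0\|^2\le2$. Therefore $\widetilde G=V_0^*\widetilde\Lambda V_0$ satisfies

$$
\|U^*\Lambda U-\widetilde G\|_F=O(\sqrt{\zeta N'}),\qquad\|\widetilde G\|\le2 .
$$

Estimate (7) applies to $\widetilde G$, with $\sigma=b\sum_I\lambda_Ib_I$ and $Q_1=Q$, uniformly in the $\lambda_I$.

The columns within $\sqrt p$ grid steps of a cell boundary form an $O(Q/\sqrt p)=o(1)$ fraction, and each has norm at most two. In any other column, the entries outside its cell have $|w|\ge\sqrt p$. Their squares sum to

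$$
O_\zeta\big(Q^{2d+2}p^{-(d+2)/2}\big)=o(1).
$$

Hence $\|\operatorname{off}(\widetilde G)\|_F=o(\sqrt{N'})$. Taking $\zeta$ small in terms of $\varepsilon$ and $d$ completes the proof. ∎

## B Proof of Lemma 4.1

We adapt the separation argument of [OAId]. Place the polynomial multiplication tensor $\sum_{u,c\in[t]}e_u\otimes e_{u+c}\otimes e_c$ at $(O,O',Z)$. By evaluation and interpolation, it is a restriction of $\mathcal D_{\{O,O',Z\}}(2t-1)$. Take its tensor product with $\mathcal T$.

At $O'$, on the $a$th summand, replace the index $u+c$ by $v=u+c-a$, and discard it unless $v\in[t]$. For real $z\ne0$, apply the diagonal weights $z^{2au-a^2}$ at $O$, $z^{-2av}$ at $O'$, and $z^{c^2}$ at $Z$. Since $u-v=a-c$, their product is $z^{(a-c)^2}$.

The resulting tensor $\mathcal T(z)$ is thus a polynomial in $z$ of degree at most $t^2$. Its constant term has $c=a$ and $v=u$, so it equals $\mathcal T'\otimes\mathcal D_{\{O,O'\}}(t)$.

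The constant term of $\mathcal T(z)^{\otimes s}$ is a linear combination of its values at $st^2+1$ nonzero points. Apply (3), divide by $s$, and let $s\to\infty$. This gives

$$
H(\mathcal T')+|OO'|\log t\le H(\mathcal T)+\tfrac12\big(|OO'|+|OZ|+|O'Z|\big)\log(2t).
$$

Apply this inequality to $\mathcal T^{\otimes i}$, whose label has $t^i$ values. Dividing by $i$ and letting $i\to\infty$ removes the factor two inside the logarithm. ∎
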